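\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\z}{\zeta}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}

\title{How far do activated random walkers spread in $\Z^d$?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $n$ activated random walkers released at the origin of $\Z^d$ visit a Euclidean ball, up to a polynomially smaller error, and fall asleep in it at the critical density. The same density governs the stationary distribution on a large convex set. This proves the ball conjecture and the density conjecture in every dimension and at every sleep rate. The error bounds are new even on $\Z$.
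\end{abstract}

\maketitle

\section{Three experiments and one density}

In Activated Random Walk (ARW) on $\Z^d$, every particle is either active or asleep. Active particles perform independent simple random walks with jump rate $1$, and one that has a site to itself falls asleep at rate $\lambda\in(0,\infty)$. A sleeper does not move, and is woken by any particle that lands on it. See \cite{Rolla} for a survey. Following Levine and Silvestri \cite{LS21}, we compare three ways of extracting a density from these rules.

\medskip
\textbf{Experiment 1.} Put an active particle at each site independently with probability $\rho$, and let $w(0)$ count the jumps and sleep attempts ever made at the origin. There is a \emph{critical density} $\z_c=\z_c(d,\lambda)$ such that $w(0)$ is almost surely finite if $\rho<\z_c$, and almost surely infinite if $\rho>\z_c$ \cite{RS,RSZ}. It is known that $0<\z_c<1$ for all $d$ and $\lambda$ \cite{RS,SiT,ST,HRR,AFG}.

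\medskip
\textbf{Experiment 2.} Release $n$ active particles at the origin, and let $A_n$ be the set of sites that they visit. The \emph{ball conjecture} says that $A_n$ is asymptotically a centered Euclidean ball of volume $n/\z_c$.

\medskip
\textbf{Experiment 3.} Put one active particle at each site of a finite set $V$, and kill the particles that leave $V$. The law $\pi_V$ of the final configuration is stationary for the Markov chain that repeatedly adds a particle and stabilizes \cite{LL}. The \emph{density conjecture} says that, when $V$ is a large box, the density of sleepers under $\pi_V$ is close to $\z_c$.

\medskip
For $d=1$, the main theorem of \cite{LS21} bounds the density of the aggregate between a variant $\z_{out}$ of the critical density and a variant $\z_{in}$ of the stationary density. Hoffman, Johnson and Junge \cite{HJJ} then proved both conjectures on $\Z$, with exponentially small probabilities for deviations of order $n$, and Forien \cite{Forien} found a second proof. Also on $\Z$, Johnson and Richey \cite{JR} showed that $w(0)$ has a stretched exponential tail for every $\rho<\z_c$, and local densities were studied in \cite{HRS,JJM}.

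To our knowledge, both conjectures have remained open for all $d\ge2$; see \cite[Conjectures 1, 2, 11 and 12]{LS24}. Even on $\Z$ no power saving in the error was known. Johnson, Junge and Meisel \cite[Section 1.4]{JJM} point to the problem of showing that the fluctuation exponent in Experiment 3 is less than $1$. We settle these questions here.

\section{Main result}

Write $B_r(x)=\{y\in\Z^d:|y-x|<r\}$ and $B_r=B_r(0)$. Call a subset of $\Z^d$ \emph{convex} if it is the intersection of $\Z^d$ with a convex subset of $\R^d$. Let $r_n$ be the radius of a Euclidean ball of volume $n/\z_c$. We build all the sets $A_n$ from the same stacks of instructions.

For every $d\ge1$ there is $\gamma=\gamma(d)>0$ such that the next three theorems hold for every $\lambda\in(0,\infty)$.

\begin{Theorem}[Aggregate]\label{th:ball}
Almost surely, for all large $n$,
\[ B_{r_n-r_n^{1-\gamma}}\subseteq A_n\subseteq B_{r_n+r_n^{1-\gamma}}, \]
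and the final number of sleepers in every convex set $D$ is within $r_n^{d-\gamma}$ of $\z_c\,\#(D\cap B_{r_n})$.
\end{Theorem}

\begin{Theorem}[Stationary state]\label{th:stat}
Let $R$ be large and let $V\subseteq B_R$ be convex. With $\pi_V$-probability at least $1-e^{-R^\gamma}$, the number of sleepers in every convex set $D\subseteq V$ is within $R^{d-\gamma}$ of $\z_c\,\#D$.
\end{Theorem}

\begin{Theorem}[Subcritical odometer]\label{th:sub}
In Experiment 1 with $\rho<\z_c$, we have $\PP(w(0)\ge T)\le e^{-T^\gamma}$ for all large $T$.
\end{Theorem}

The densities of \cite{LS21} make sense in any dimension. Namely, $\z_{out}$ is the supremum of the $\rho$ for which $\E\,w(0)^3<\infty$, and $\z_{in}$ is the limit superior, over growing cubes $V$, of the least density that is exceeded with $\pi_V$-probability at most $(\#V)^{-20}$.

\begin{Corollary}
In every dimension, $\z_{in}=\z_{out}=\z_c$.
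\end{Corollary}
\begin{proof}
Theorem \ref{th:stat} gives $\z_{in}=\z_c$. Theorem \ref{th:sub} gives $\z_{out}\ge\z_c$, and the reverse inequality holds because $w(0)=\infty$ above $\z_c$.
\end{proof}

We start from an idea of \cite{LS21}, also used in \cite{JJM}: once the odometer is prescribed on the boundary of a region, the configuration inside is exactly stationary, so one can take a union bound over the boundary values. Forien \cite{Forien} used a margin in the density to shorten such a union bound on $\Z$. The new point is that, at a well chosen scale, the boundary values for many disjoint balls can be specified well enough with \emph{much less than one bit per ball}. We find this scale by the pigeonhole argument familiar from regularity lemmas \cite{GT}. The passage from local estimates to the limit shape uses test functions, as in the homogenization of nonlinear elliptic equations \cite{CSW,AS}, and the limiting odometer is that of the divisible sandpile \cite{LP}.

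\subsection{Organization of the paper}
Section \ref{s:defs} sets up the model. Section \ref{s:stat}, the heart of the paper, shows that the stationary density concentrates at some constant $\z$. Section \ref{s:crit} identifies $\z$ with $\z_c$ and proves Theorems \ref{th:stat} and \ref{th:sub}. Sections \ref{s:inner} and \ref{s:outer} prove Theorem \ref{th:ball}. Five estimates that do not involve ARW are proved in Appendix \ref{app}.

\section{Precise definitions; Least action; Strong Markov property}\label{s:defs}

\subsection{Notation}
For finite $V\subset\Z^d$, let $\partial V$ be its outer boundary and $\bar V=V\cup\partial V$. Put $\Delta F(x)=\frac1{2d}\sum_{y\sim x}F(y)-F(x)$, so that $\Delta|x|^2=1$. Let $G_Vf$ be the solution of $-\Delta F=f$ on $V$ that vanishes off $V$, and let $G_V(x,y)$ be the kernel of $G_V$. Let $H_Vg$ be the harmonic extension to $V$ of $g|_{\partial V}$. For $U\subseteq V$ we have, on $U$,
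\begin{equation}\label{eq:rep}
F=H_UF-G_U\Delta F,\qquad G_Uf=G_Vf-H_UG_Vf .
\end{equation}
If $V\subseteq B_R(x)$ and $R\ge1$, then
\begin{equation}\label{eq:green}
G_V1\le(R+1)^2,\qquad G_V(y,z)\le CR,\qquad G_{B_R(x)}1(x)\ge R^2 .
\end{equation}
In particular $G_V$ has norm at most $(R+1)^2$ on $\ell^2(V)$. A convex subset of $B_R$ has at most $C\ell R^{d-1}$ sites within distance $\ell\ge1$ of its complement.

We write $\|\cdot\|_\infty$, $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$ for functions on $\Z^d$, and $\|\cdot\|_{L^p}$ for random variables. The constants $c,C>0$ may change from line to line. Up to the end of Section \ref{s:stat}, and in the appendix, they depend only on $d$. Elsewhere they may also depend on $\lambda$ and $\rho$.

\subsection{Stacks}
To each site $x$ attach uniformly random neighbours $\iota_x(1),\iota_x(2),\dots$ and \emph{marks} $\xi_x(0),\xi_x(1),\ldots\in\{0,1\}$ of mean $q=\lambda/(1+\lambda)$, all independent. These are the usual stacks of instructions \cite{RS,Rolla}, re-indexed: $\iota_x(k)$ is the $k$th jump instruction, and $\xi_x(k)$ records whether a sleep instruction lies between the $k$th jump instruction and the next one. \emph{Firing} $x$ moves one particle according to the first unused jump at $x$. If we start from active particles $\eta:\Z^d\to\N$ and fire each $x$ exactly $u(x)$ times, then the number of particles at $x$ becomes
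\[ \eta_u(x)=\eta(x)-u(x)+\sum_{y\sim x}\#\{1\le k\le u(y):\iota_y(k)=x\}. \]
We say that $u$ \emph{stabilizes} $\eta$ on $V$ if $\eta_u(x)\le\xi_x(u(x))$ for all $x\in V$.

Given a finite $V$ and $g:\partial V\to\N$, first fire each $y\in\partial V$ exactly $g(y)$ times, supplying particles there as needed. Then fire sites of $V$ at which the last inequality fails, in some fixed order of priority, until there are none. This ends almost surely. Call the resulting odometer $u_V^g$, and write $u_V$ when $g=0$. The final configuration $\eta_{u_V^g}\in\{0,1\}^V$ is the indicator of the sleepers. We will sometimes run the same procedure with marks replaced by $0$ or by $1$.

The \emph{least action principle} states that $u_V^g$ is the smallest function $\bar V\to\N$ that equals $g$ on $\partial V$ and stabilizes $\eta$ on $V$. Indeed, suppose that $v$ is such a function, and that the current odometer $u\le v$ has $u(x)=v(x)$. Then $\eta_u(x)\le\eta_v(x)\le\xi_x(u(x))$, so $x$ is not fired.

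\begin{Lemma}[Comparison]\label{le:comp}
Let $U,V$ be finite and let $g:\partial U\to\N$.
\begin{enumerate}
\item[(i)] If $U\subseteq V$ and $u_V\ge g$ on $\partial U$, then $u_V\ge u_U^g$ on $U$.
\item[(ii)] If $u_V\le g$ on $\partial U$, then $u_V\le u_U^g$ on $U$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Lowering $u$ at sites other than $x$ can only lower $\eta_u(x)$. So in case (i), $u_V$ still stabilizes $\eta$ on $U$ after its values on $\partial U$ are lowered to $g$. In case (ii), the function equal to $\min(u_V,u_U^g)$ on $U$ and to $u_V$ elsewhere stabilizes $\eta$ on $V$. In both cases apply least action.
\end{proof}

The next lemma is the Strong Markov property of \cite{LS21}, combined with the exact sampling argument of \cite{LL}.

\begin{Lemma}[Fresh Stacks]\label{le:fresh}
Fix $U$, $\eta$ and $g$. Let $v$ be the odometer obtained with all marks replaced by $0$, or with all marks replaced by $1$. The shifted stacks $\iota_x(v(x)+\cdot)$, $\xi_x(v(x)+\cdot)$ have the original law and are independent of the jumps used by $v$.

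In the second case, conditionally on the event that $\eta_v=1$ on $U$, the final configuration of $u_U^g$ has law $\pi_U$. This event always occurs if $\eta\ge1$ on $U$.
\end{Lemma}
\begin{proof}
The event $\{v=f\}$ is determined by the jumps $\iota_x(k)$ with $k\le f(x)$, which gives the first claim. With marks $1$, only sites holding at least two particles fire. These firings are allowed whatever the true marks are, and they never empty a site. If $\eta_v=1$ on $U$, it remains to stabilize $\one_U$ with the shifted stacks.
\end{proof}

\begin{Lemma}[The Odometer Is Nearly A Potential]\label{le:noise}
Let $R$ be large, and let $V\subseteq B_R(x_0)$, $\eta\le2$ and $g\le R^{5/2}$ be deterministic. Let $u=u_V^g$, possibly with marks replaced by constants. With probability at least $1-\exp(-R^{1/20})$,
\[ |u-H_Vg-G_V(\eta-\eta_u)|\le R^{9/5}\quad\text{on }V. \]
\end{Lemma}
\begin{proof}
Condition on the marks. Stop the procedure early if some site has fired $\lceil4R^{5/2}\rceil$ times, and let $v$ be the stopped odometer. Fix $x\in V$ and put $\Gamma=G_V(x,\cdot)$. Let $\mathcal M(x)$ be the sum of $\Gamma(z)-\Gamma(y)-\Delta\Gamma(y)$ over all the jumps $y\to z$ performed. The terms $\Gamma(z)-\Gamma(y)$ add up to $G_V(\eta_v-\eta)(x)$, and the terms $\Delta\Gamma(y)$ add up to $H_Vg(x)-v(x)$. Hence
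\[ v=H_Vg+G_V(\eta-\eta_v)+\mathcal M\quad\text{on }V. \]
The summands of $\mathcal M(x)$ are martingale differences. A summand coming from $y$ lies in an interval of length $2E(y)^{1/2}$, where $E(y)=\sum_{z\sim y}(\Gamma(z)-\Gamma(y))^2$. Since $\sum_yE(y)=4d\,\Gamma(x)\le CR$, the sum of $E(y)$ over all jumps is at most $CR^{7/2}$. By Hoeffding's lemma and optional stopping, $\E e^{t\mathcal M(x)}\le\exp(Ct^2R^{7/2})$ for all real $t$. Thus $\PP(|\mathcal M(x)|>R^{9/5})\le2\exp(-cR^{1/10})$.

If $|\mathcal M|\le R^{9/5}$ throughout $V$, then $v<4R^{5/2}$, because $\eta_v\ge0$ on $V$. So the procedure was not stopped early, and $v=u$.
\end{proof}

\section{The stationary density}\label{s:stat}

For $\s$ of law $\pi_V$ and $\rho\in[0,1]$, we measure the distance from $\s$ to the constant $\rho$ by
\[ D_V(\rho)=\|G_V(\s-\rho)\|_\infty . \]

\begin{Proposition}\label{pr:main}
There are $\z=\z(d,\lambda)\in[0,1]$ and $a=a(d)\in(0,\frac1{20})$ such that, for all large $R$ and all convex $V\subseteq B_R$,
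\[ \PP\big(D_V(\z)>R^{2-a}\big)\le e^{-R^a}. \]
\end{Proposition}

\textbf{Overview of the proof.} The odometer is close to a function with bounded Laplacian. At most scales $r$, such a function is determined to accuracy $o(r^2)$ by $o(1)$ bits per ball of radius $r$. For deterministic boundary values, disjoint balls are independent and exactly stationary. So a union bound over the boundary values costs less than the law of large numbers gains, and the density in $V$ must be close to the mean density at scale $r$. To obtain a power of $R$, we run this argument relative to an assumed bound on $D_V$, and show that the bound can be halved.

\medskip
We first explain why approximate boundary values suffice.

\begin{Lemma}[Sandwich]\label{le:sand}
Let $R$ be large. Fix $U\subseteq V\subseteq B_R$, $\s'\in\{0,1\}^V$ and $h\in[R^{9/5},R^{12/5}]$, and let $\s$ be the stabilization of $\one_V$. There are configurations $\s^+$ and $\s^-$, each of law $\pi_U$ and depending only on the stacks in $\bar U$, with the following property. Outside an event of probability $3\exp(-R^{1/20})$, if $|G_V(\s-\s')|\le h$ on $\partial U$, then
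\[ G_U\s^+-7h\le G_U\s\le G_U\s^-+7h\quad\text{on }U. \]
\end{Lemma}
\begin{proof}
Put $\phi=G_V(1-\s')\ge0$, $g^-=\max(0,\lceil\phi-2h\rceil)$ and $g^+=\lfloor\phi+2h\rfloor$. Let $v^\pm=u_U^{g^\pm}$, started from $\one_U$, and let $\s^\pm$ be the final configurations. They have law $\pi_U$ by Lemma \ref{le:fresh}.

Assume the conclusion of Lemma \ref{le:noise} for $u=u_V$ and for $v^\pm$. On $\partial U$ we then have $|u-\phi|\le2h$, so $g^-\le u\le g^+$ and $|u-g^\pm|\le4h$. Lemma \ref{le:comp} gives $v^-\le u\le v^+$ on $U$. By \eqref{eq:rep},
\[ G_U\s\le H_Uu+G_U1-u+2h\le H_Ug^-+G_U1-v^-+6h\le G_U\s^-+7h . \]
The lower bound is symmetric.
\end{proof}

Define the local averages and their stationary mean by
\[ Y_x^r(f)=\frac{G_{B_r(x)}f(x)}{G_{B_r(x)}1(x)},\qquad\mu(r)=\E\,Y_0^r(\s),\quad\s\sim\pi_{B_r}. \]
By \eqref{eq:green}, $|\mu(r)-\rho|\le r^{-2}\,\E D_{B_r}(\rho)$.

We use four large parameters $A$, $K\in\N$, $M$ and $L_0$. They are chosen in this order, each large in terms of $d$ and the previous ones. The constants $c,C$ do not depend on them. Put
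\[ \alpha=1/\log M,\qquad\beta=A\alpha,\qquad J=K^8,\qquad\nu=d(d+4)/4 . \]
Thus $M^\alpha=e$ and $M^\beta=e^A$, while $\beta$ is as small as we like in terms of $A$ and $K$. Let $\mathrm H(R,\rho,b)$ be the statement
\[ \|D_U(\rho)\|_{L^p}\le b\,p^\beta s^{2-\alpha}\quad\text{for all }p\ge1,\ 1\le s\le R\text{ and convex }U\subseteq B_s . \]
For $L\ge1$, let $m_L$ be a median of the $J$ numbers $\mu(r_j)$, where $r_j=LK^{2j}$ and $1\le j\le J$.

\begin{Proposition}[Self-Improvement]\label{pr:step}
Let $L\ge L_0$ and $ML\le R\le M^2L$. Suppose that $\mathrm H(R,\rho,b)$ holds with $\rho\in[0,1]$ and $b\ge1$. Then for all convex $V\subseteq B_R$ and all $p\ge1$,
\[ \|D_V(m_L)\|_{L^p}\le\tfrac1{50}\,b\,p^\beta R^{2-\alpha}. \]
\end{Proposition}

Fix $V$ and $\tau\ge1$, write $G=G_V$, and put $\delta=b\tau^\beta R^{-\alpha}$. In four steps we will prove that
\begin{equation}\label{eq:goal}
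\PP\big(D_V(m_L)>Ce^{-A/(d+4)}\delta R^2\big)\le e^{-\tau}.
\end{equation}
Integrating over $\tau$ and taking $A$ large then gives Proposition \ref{pr:step}.

Since $D_V\le4R^2$, we may assume that $\delta\le4e^A$, and hence that $\tau\le R^{2/A}$. We will apply Lemma \ref{le:sand} to at most $\exp(R^{2\nu/A})$ deterministic triples $(U,\s',h)$. In each of them $h$ lies in the permitted range, because $R^{-\alpha}\le\delta\le4e^A$ and $R$ is large. We discard the exceptional events of that lemma once and for all. Their total probability is at most $e^{-\tau}/3$.

\subsection*{Step 1: smoothness at all scales}
Call $\s\in\{0,1\}^V$ \emph{$(s,h)$-smooth} if there is $f:V\to\R$ with
\[ \|f\|_\infty\le h/s^2,\qquad\|G(\s-\rho-f)\|_\infty\le h . \]
This property is preserved when $s$ decreases or $h$ increases. For a constant $\Lambda=\Lambda(d)\ge2$ to be chosen, put
\[ h(s)=\Lambda\delta s^2(R/s)^{(\nu+1)\beta},\qquad s_i=R\Lambda^{-i},\qquad h_i=h(s_i). \]
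Then $h_{i+1}\le h_i/\Lambda$. Let $I$ be the first index with $s_I\le R^{1-1/A}$. We show by downward induction that the stabilization $\s$ of $\one_V$ is likely to be $(s_i,h_i)$-smooth for all $0\le i\le I$.

For $i=I$ we can take $f=\s-\rho$, because $h_I/s_I^2\ge R^{-\alpha}R^{(\nu+1)\alpha}\ge1$.

Let $i<I$. By Lemma \ref{le:net}(ii), there is a deterministic set $\mathcal N_i$ of at most $\exp(C(R/s_{i+1})^\nu)$ configurations such that every $(s_{i+1},h_{i+1})$-smooth $\s$ satisfies $\|G(\s-\s')\|_\infty\le Ch_{i+1}$ for some $\s'\in\mathcal N_i$. Choose a set $X_i\subseteq B_R$ of at most $C(R/s_i)^d$ points that comes within $s_i/2$ of every point of $B_R$. Apply Lemma \ref{le:sand} with $h=Ch_{i+1}$ to every $\s'\in\mathcal N_i$ and every $U=V\cap B_{s_i}(x)$ with $x\in X_i$.

Put $p_i=C'\tau(R/s_{i+1})^\nu$. By $\mathrm H(R,\rho,b)$ and Markov's inequality, each resulting configuration $\s^\pm$ satisfies
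\[ \|G_U(\s^\pm-\rho)\|_\infty\le e\,b\,p_i^\beta s_i^{2-\alpha}
 =e\,\delta s_i^2(C'\Lambda^\nu)^\beta(R/s_i)^{\nu\beta+\alpha}\le3h_i/\Lambda, \]
except with probability $e^{-p_i}$. If $C'=C'(d)$ is large, these failure probabilities, summed over $i$, $\s'$, $x$ and the sign, total at most $e^{-\tau}/3$.

Suppose that none of these failures occurs and that $\s$ is $(s_{i+1},h_{i+1})$-smooth. The sandwich gives $\|G_U(\s-\rho)\|_\infty\le Ch_i/\Lambda$ for all our sets $U$. By Lemma \ref{le:patch}, $\s$ is $(s_i,Ch_i/\Lambda)$-smooth. Here $C$ does not depend on $\Lambda$, so taking $\Lambda\ge C$ completes the induction.

We may therefore assume that $\s$ belongs to the deterministic set $\mathcal S$ of configurations that are $(s,\Lambda^2h(s))$-smooth for every $s\in[R^{1-1/A},R]$.

\subsection*{Step 2: scales of small entropy}
Put $N=\Lambda^3e^{2(\nu+1)A}\delta$. Using smoothness at scale $L$, fix for each $\s\in\mathcal S$ a function $f_\s$ with
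\begin{equation}\label{eq:fs}
\|f_\s\|_\infty\le N,\qquad\|G(\s-\rho-f_\s)\|_\infty\le NL^2 .
\end{equation}
Let $\Pi_\ell$ be the orthogonal projection of $\ell^2(V)$ onto the eigenvectors of $-\Delta$, with zero boundary values, whose eigenvalues are at most $\ell^{-2}$. Call $\s\in\mathcal S$ \emph{regular at $j$} if
\[ \|(\Pi_{r_j/K}-\Pi_{Kr_j})f_\s\|_2^2\le4N^2\,\#V/J . \]
These $J$ projections are mutually orthogonal. So every $\s\in\mathcal S$ is regular at no fewer than $3J/4$ indices.

Fix $j$, and write $r=r_j$, $\mu=\mu(r)$, $Y_x=Y_x^r$ and $Q=(R/r)^d$. Since $M$ is large, $R/r\ge\sqrt M$. The operator $G$ has norm at most $K^2r^2$ on the range of $\Pi_{r/K}-\Pi_{Kr}$, and at most $r^2/K^2$ on the range of $1-\Pi_{r/K}$. As $J=K^8$, every $\s$ that is regular at $j$ satisfies
\[ \|Gf_\s-G\Pi_{Kr}f_\s\|_2\le CK^{-2}Nr^2R^{d/2}. \]
Apply Lemma \ref{le:net}(i) with $\ell=Kr$ and $\e=K^{-4}$. We obtain a deterministic set $\mathcal N\subseteq\mathcal S$ with
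\begin{equation}\label{eq:entropy}
\log\#\mathcal N\le CQK^{-d}\log K\le QK^{-1/2},
\end{equation}
such that every $\s$ that is regular at $j$ has a partner $\s'\in\mathcal N$ with
\begin{equation}\label{eq:partner}
\|G(f_\s-f_{\s'})\|_2\le CK^{-2}Nr^2R^{d/2}.
\end{equation}

\subsection*{Step 3: averaging over small balls}
Put $\theta=K^{-1/(d+4)}$ and $V_r=\{x:B_r(x)\subseteq V\}$. Fix $\s'\in\mathcal N$, and define
\[ \psi=G(f_{\s'}+\rho-\mu). \]
The hypothesis at scale $r\ge R/M^2$ gives $|\mu-\rho|\le C\delta$. Smoothness at scale $R$ gives $\|G(\s'-\rho)\|_\infty\le C\delta R^2$. Also $NL^2\le e^{-A}\delta R^2$, since $M$ is large. Hence $\|\psi\|_\infty\le C\delta R^2$.

For each $x\in V_r$, apply Lemma \ref{le:sand} to $\s'$, $U=B_r(x)$ and $h=3\theta Nr^2$, and call the resulting configurations $\s_x^\pm$. Let $Z_x$ be the truncation to $[-2N,2N]$ of $Y_x(\s_x^-)-\rho$ if $\psi(x)\ge0$, and of $Y_x(\s_x^+)-\rho$ otherwise. By the hypothesis at scale $r$,
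\begin{equation}\label{eq:Z}
\|Z_x\|_{L^p}\le CbR^{-\alpha}p^\beta,\qquad|\E Z_x-(\mu-\rho)|\le C\delta^2/N\le Ce^{-A}\delta .
\end{equation}

Put $S=\sum_{x\in V_r}\psi(x)(Z_x-\E Z_x)$. Split $V_r$ into residue classes modulo $\lceil2r+2\rceil$. There are at most $Cr^d$ classes, and each carries at most $CQ$ terms, which are independent. By Lemma \ref{le:avg} and the triangle inequality,
\[ \|S\|_{L^p}\le C\delta R^{d+2}\,bR^{-\alpha}\min\{(p/Q)^{1/2},(p/Q)^\beta\}. \]
Take $p=\tau+2QK^{-1/2}$. The minimum is a subadditive function of $p$, so it is at most $2K^{-1/4}+(\tau/Q)^\beta$. Moreover $K^{-1/4}\le\theta$ and $Q^{-\beta}\le e^{-A/2}$. By Markov's inequality,
\begin{equation}\label{eq:S}
|S|\le C\delta^2R^{d+2}(\theta+e^{-A/2})
\end{equation}
except with probability $e^{-p}$. By \eqref{eq:entropy} and $Q\ge\sqrt M$, the bound \eqref{eq:S} holds simultaneously for all $j$ and all $\s'\in\mathcal N$, except with probability $e^{-\tau}/3$. We assume that it does. The rest of the proof of \eqref{eq:goal} is deterministic.

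Let $\s$ be regular at $j$, let $\s'$ be its partner, and put $\hat f=(f_\s+\rho-\mu)\one_V$, so that $\|\hat f\|_\infty\le CN$. By \eqref{eq:rep} and \eqref{eq:fs}, every $x\in V_r$ satisfies
\begin{equation}\label{eq:Y}
|Y_x(\s)-\mu-Y_x(\hat f)|\le2NL^2/r^2\le\theta N,\qquad|Y_x(\s)-\rho|\le2N .
\end{equation}
Call $x\in V_r$ \emph{bad} if $|G(f_\s-f_{\s'})|>\theta Nr^2$ somewhere on $\partial B_r(x)$. For bad $x$, Lemma \ref{le:interp} shows that the square of this function has sum at least $cN^2(\theta r^2)^{2+d/2}$ over $B_{3r}(x)$. Summing over $x$ and using \eqref{eq:partner}, the number of bad sites is at most
\[ CK^{-4}\theta^{-2-d/2}R^d\le C\theta R^d . \]

If $x$ is not bad, then $|G(\s-\s')|\le3\theta Nr^2$ on $\partial B_r(x)$. The sandwich gives
\[ Y_x(\s_x^+)-21\theta N\le Y_x(\s)\le Y_x(\s_x^-)+21\theta N . \]
By the second bound in \eqref{eq:Y}, these inequalities survive the truncation. Together with \eqref{eq:Z} and \eqref{eq:Y} they yield
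\[ \psi(x)Y_x(\hat f)\le\psi(x)(Z_x-\E Z_x)+C\delta R^2(\theta N+e^{-A}\delta). \]
If $x$ is bad, then both $\psi(x)Y_x(\hat f)$ and $\psi(x)(Z_x-\E Z_x)$ are at most $C\delta R^2N$ in absolute value. Summing over $x$, and using \eqref{eq:S} and $\delta\le N$, we get
\begin{equation}\label{eq:weighted}
\sum_{x\in V_r}\psi(x)Y_x(\hat f)\le CR^{d+2}(\theta N^2+e^{-A/2}\delta^2).
\end{equation}

\subsection*{Step 4: back to the supremum norm}
We claim that the left side of \eqref{eq:weighted} is within $CN^2rR^{d+1}$ of $\langle G\hat f,\hat f\rangle$. Write $Y_x(\hat f)=\sum_zk(z)\hat f(x+z)$, where $k$ is a probability measure on $B_r$. Since $\#(V\setminus V_r)\le CrR^{d-1}$, we may extend the sum to all $x\in V$, after which it equals $\sum_zk(z)\langle\psi(\cdot-z),\hat f\rangle$. For $z\in B_r$,
\[ \|\psi(\cdot-z)-\psi\|_2\le Cr\langle\psi,-\Delta\psi\rangle^{1/2}\le CNrR^{1+d/2}. \]
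Also $\|\psi-G\hat f\|_2\le CNr^2R^{d/2}$ by \eqref{eq:partner}, and $\|\hat f\|_2\le CNR^{d/2}$. The claim follows from the Cauchy--Schwarz inequality.

The ratio $N/\delta$ depends only on $A$ and $d$. So we can choose $K$ with $\theta N^2\le e^{-A/2}\delta^2$, and then $M$ with $r/R\le\theta$. This gives
\[ \|G\hat f\|_2^2\le(R+1)^2\langle G\hat f,\hat f\rangle\le Ce^{-A/2}\delta^2R^{d+4}. \]
By \eqref{eq:fs}, $G(\s-\mu)$ is uniformly within $NL^2\le e^{-A}\delta R^2$ of $G\hat f$. By smoothness at scale $e^{-A}R$, it is also uniformly within $Ce^{-2A}\delta R^2$ of some $G\chi$ with $\|\chi\|_\infty\le C\delta$. Thus $\|G\chi\|_2\le Ce^{-A/4}\delta R^{2+d/2}$. Lemma \ref{le:interp}, applied to $\chi/(C\delta)$, now gives
\[ \|G(\s-\mu)\|_\infty\le Ce^{-A/(d+4)}\delta R^2 . \]
The real numbers $\mu$ that satisfy this inequality form an interval. It contains $\mu(r_j)$ for at least $3J/4$ indices $j$, so it contains $m_L$. This proves \eqref{eq:goal} and Proposition \ref{pr:step}. \qed

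\subsection*{Closing the argument}
We deduce Proposition \ref{pr:main}. Fix a large $R_*$ and put $\rho=\mu(R_*)$. Let $b\ge1$ be the least number for which $\mathrm H(R_*,\rho,b)$ holds. It is finite because $D_U\le4s^2$ for $U\subseteq B_s$.

Proposition \ref{pr:step} with $V=B_R$ and $p=1$ gives $|\mu(R)-m_L|\le\frac1{50}bR^{-\alpha}$ whenever $L\ge L_0$ and $ML\le R\le\min(M^2L,R_*)$. Taking $L=R/M$, we get
\[ |\mu(R)-\mu(R')|\le\tfrac2{50}\,bR^{-\alpha}\qquad\text{for }ML_0\le R\le R'\le\min(MR,R_*). \]
Sum this along $R,MR,M^2R,\dots$, using $M^\alpha=e$. For $ML_0\le R\le R_*$ we obtain
\begin{equation}\label{eq:cauchy}
|\mu(R)-\rho|\le\tfrac4{50}\,bR^{-\alpha},\qquad|m_{R/M}-\rho|\le\tfrac5{50}\,bR^{-\alpha}.
\end{equation}
Since $G_V1\le4R^2$, Proposition \ref{pr:step} now gives $\|D_V(\rho)\|_{L^p}\le\frac{21}{50}\,b\,p^\beta R^{2-\alpha}$ for these $R$ and all convex $V\subseteq B_R$. For smaller $R$, the trivial bound is at most $b_0R^{2-\alpha}$, where $b_0=4(ML_0)^\alpha$. By minimality $b\le\max(b/2,b_0)$. Hence $b\le b_0$, whatever the value of $R_*$.

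By \eqref{eq:cauchy}, $\mu(R)$ converges to a limit $\z$. Letting $R_*\to\infty$, we see that $\mathrm H(R,\z,b_0)$ holds for all $R$. Markov's inequality with $p=R^{1/(2A)}$ gives
\[ \PP\big(D_V(\z)>e\,b_0R^{2-\alpha/2}\big)\le\exp(-R^{1/(2A)}), \]
so we can take $a=\alpha/3$. \qed

\section{The critical density}\label{s:crit}

The next lemma says that the odometer behaves locally like a solution of $\eta+\Delta u=\z$.

\begin{Lemma}[Test Functions]\label{le:test}
Let $r$ be large and $B=B_r(x)$. Let $\eta:B\to\{0,1\}$ and $\Phi:\bar B\to(-\infty,r^{12/5}]$ be deterministic, and put $\Theta=G_B(\eta+\Delta\Phi-\z)(x)$. With probability at least $1-6e^{-r^a}$, the following hold for every finite $V$ and every initial configuration that agrees with $\eta$ on $B$.
\begin{enumerate}
\item[(i)] If $B\subseteq V$ and $u_V\ge\Phi$ on $\partial B$, then $u_V(x)\ge\Phi(x)+\Theta-3r^{2-a}$.
\item[(ii)] If $u_V\le\Phi$ and $\Phi\ge4r^2$ on $\partial B$, then $u_V(x)\le\Phi(x)+\Theta+3r^{2-a}$.
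\end{enumerate}
\end{Lemma}
\begin{proof}
By \eqref{eq:rep}, $\Phi(x)+\Theta=H_B\Phi(x)+G_B(\eta-\z)(x)$. By Lemma \ref{le:comp}, it suffices to bound $u_B^g(x)$, with $g=\max(0,\lceil\Phi\rceil)$ in case (i) and $g=\lfloor\Phi\rfloor$ in case (ii). Each use below of Lemma \ref{le:noise} or Proposition \ref{pr:main} fails with probability at most $e^{-r^a}$.

(i) Let $u'$ be the odometer of $\eta+\one_B$ with boundary values $g$. Its final configuration has law $\pi_B$. So Lemma \ref{le:noise} and Proposition \ref{pr:main} give
\[ u'\ge H_Bg+G_B(\eta+1-\z)-2r^{2-a}. \]
Let $v$ be the odometer of $\one_B$ with zero boundary values and all marks replaced by $0$. It empties $B$, and $v\le G_B1+r^{9/5}$ by Lemma \ref{le:noise}. Let $\tilde u$ be the odometer of $\eta$ with boundary values $g$, for the stacks shifted by $v$. Then $v+\tilde u$ stabilizes $\eta+\one_B$ on $B$, so $\tilde u\ge u'-v$ by least action. This is the required bound for $\tilde u$, which has the same law as $u_B^g$ by Lemma \ref{le:fresh}.

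(ii) Let $v$ be the odometer of $\eta$ with boundary values $g$ and all marks replaced by $1$. By Lemma \ref{le:noise}, $v\ge\min g-(r+1)^2-r^{9/5}>0$ on $B$. Every site has fired, so $\eta_v=1$ on $B$. Conditionally on $\eta_v=1$, the final configuration of $u_B^g$ has law $\pi_B$. Now apply Proposition \ref{pr:main} and Lemma \ref{le:noise}.
\end{proof}

\begin{Lemma}[Below Density $\z$]\label{le:below}
Let $0\le\rho<\z$, $\kappa=(\z-\rho)/2$, $z\in\Z^d$ and $s\in[1,\infty]$. Suppose that on $B_{2s}(z)$ the configuration $\eta$ is i.i.d.\ Bernoulli$(\rho)$ and independent of the stacks. If $T$ is large in terms of $\kappa$ and $d$, then with probability at least $1-\exp(-T^{a/3})$, every finite $V$ with $u_V\le\kappa s^2$ on $B_{2s}(z)$ satisfies $u_V(z)<T$.
\end{Lemma}
\begin{proof}
Suppose that $u_V\le\kappa s^2$ on $B_{2s}(z)$ and $u_V(z)\ge T$. Let $x$ maximize $u_V(y)-\kappa|y-z|^2$ over $y\in B_{2s}(z)$, and put $k=u_V(x)$. Then
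\begin{equation}\label{eq:pairs}
T+\kappa|x-z|^2\le k\le\kappa s^2 .
\end{equation}
Put $r=k^{9/20}$, $B=B_r(x)$ and $\Phi(y)=k+\kappa|y-z|^2-\kappa|x-z|^2$. By \eqref{eq:pairs}, we have $\bar B\subseteq B_{2s}(z)$ and $|\Phi-k|\le Ck^{19/20}$ on $\bar B$. In particular $4r^2\le\Phi\le r^{12/5}$ there. By the choice of $x$, $u_V\le\Phi$ on $\bar B$, with equality at $x$.

Now regard $(x,k)$ as a deterministic pair satisfying \eqref{eq:pairs}. We have $\Theta=G_B(\eta-\rho-\kappa)(x)$. By \eqref{eq:green}, $\sum_yG_B(x,y)^2\le Cr^3$, so Hoeffding's inequality gives $\Theta\le-\kappa r^2/2$ except with probability $e^{-cr}$. In that case Lemma \ref{le:test}(ii) rules out $u_V(x)=\Phi(x)$, except with probability $6e^{-r^a}$. For each $k$ there are at most $Ck^{d/2}$ choices of $x$. Summing over $k\ge T$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:stat} and \ref{th:sub}]
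In Experiment 1, the number of jumps from the origin is $u(0)=\sup_Vu_V(0)$ \cite{Rolla}. The number $w(0)$ lies between $u(0)$ and the position of the $(u(0)+1)$st jump instruction in the usual stack at $0$.

If $\rho<\z$, Lemma \ref{le:below} with $s=\infty$ gives $\PP(u(0)\ge T)\le\exp(-T^{a/3})$ for large $T$. Hence
\[ \PP\big(w(0)>2(1+\lambda)T\big)\le\exp(-T^{a/3})+e^{-cT}. \]
If $\z<\rho\le1$, apply Lemma \ref{le:test}(i) with $\Phi=0$ and $V=B_r$. Together with Hoeffding's inequality, it shows that $u_{B_r}(0)\ge(\rho-\z)r^2/2$ with probability tending to $1$. So $w(0)=\infty$ almost surely.

It follows that $\z=\z_c$, and Theorem \ref{th:sub} is proved. Theorem \ref{th:stat} follows from Proposition \ref{pr:main} and Lemma \ref{le:count}.
\end{proof}

\section{The inner bound}\label{s:inner}

From now on $\z=\z_c\in(0,1)$, $R=r_n$ and $R_1=\z^{1/d}R$.

\textbf{Overview of the proof.} We first spread the particles by Internal DLA. We then trap the remaining odometer between two small perturbations of an explicit radial function, which is positive exactly on $B_R$.

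\medskip
Starting from $n$ particles at the origin, fire only sites that hold at least two particles, until there are none. This leaves one active particle on each site of the Internal DLA cluster $I_n$. Almost surely, for all large $n$,
\begin{equation}\label{eq:idla}
B_{R_1-R^{2/3}}\subseteq I_n\subseteq B_{R_1+R^{2/3}} .
\end{equation}
This is a weak form of the theorem of Lawler \cite{Lawler} for $d\ge2$, and of \cite[Appendix A]{LS21} for $d=1$. By Lemma \ref{le:fresh}, the unused stacks are independent of $I_n$ and have the original law.

We therefore fix a deterministic $\eta=\one_{I_n}$ satisfying \eqref{eq:idla}, and study its stabilization. Call an event \emph{very likely} if its probability is at least $1-\exp(-R^c)$ for large $R$, uniformly in $\eta$. By Borel--Cantelli, it suffices to show that the conclusions of Theorem \ref{th:ball} are very likely.

Define $\phi(y)=R^2\varphi(|y|/R)$, where $\varphi(t)=0$ for $t\ge1$ and
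\[ \varphi(t)=2\int_t^1\big(\min(v^d,\z)\,v^{1-d}-\z v\big)\,dv\qquad(0\le t\le1). \]
Then $c(1-t)^2\le\varphi(t)\le C(1-t)$ on $[0,1]$. The function $\phi$ is $C^{1,1}$, and its continuum Laplacian is $2d(\z\one_{|y|<R}-\one_{|y|<R_1})$. Away from the spheres of radii $R$ and $R_1$, its third derivatives are $O(1/R)$.

Hence $f=\eta+\Delta\phi-\z\one_{B_R}$ is bounded, and is $O(1/R)$ outside a set of $O(R^{d-1/3})$ sites. Put $\tilde\phi=G_{B_{3R}}(\eta-\z\one_{B_R})$. Then $\tilde\phi-\phi=G_{B_{3R}}f$, whose squared $\ell^2$ norm is at most $CR^{d+4-1/3}$. By Lemma \ref{le:interp}, for large $R$,
\begin{equation}\label{eq:phi}
\|\tilde\phi-\phi\|_\infty\le\tfrac12\e R^2,\qquad\text{where }\e=R^{-\min\{a/2,\,1/(2d+8)\}} .
\end{equation}
Let $u=u_{B_{2R}}$ be the odometer of $\eta$, with killing outside $B_{2R}$.

\begin{Lemma}\label{le:profile}
It is very likely that $\|u-\phi\|_\infty\le11\e R^2$.
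\end{Lemma}
\begin{proof}
Put $r=R^{9/10}$ and $\Phi^\pm(y)=\tilde\phi(y)\pm\e(10R^2-|y|^2)$. On $B_{3R}$,
\[ \eta+\Delta\Phi^\pm=\z\one_{B_R}\mp\e . \]
It is very likely that $u\le5R^2$, by Lemma \ref{le:noise}. It is also very likely that Lemma \ref{le:test} holds for all the balls $B_r(x)$ with $x\in B_{2R}$, and all the functions $\Phi^\pm\pm m$ with integer $1\le m\le CR^2$. Assume both. By \eqref{eq:phi}, it suffices to show that $\Phi^-\le u\le\Phi^+$ on $B_{3R}$. Note that $\e r^2>3r^{2-a}+1$.

Suppose that $u-\Phi^+$ has a positive maximum over $B_{3R}$, attained at $x$, and round this maximum up to an integer $m$. Since $\Phi^+\ge\e R^2/2\ge4r^2$ on $B_{3R}$, we have $x\in B_{2R}$. Lemma \ref{le:test}(ii) applies to $\Phi^++m$, with $\Theta\le-\e r^2$. It gives $u(x)<\Phi^+(x)+m-1$, a contradiction.

Suppose next that $\Phi^--u$ has a positive maximum over $B_{3R}$, attained at $x$, and round it up to $m$. Then $\phi(x)\ge\e R^2/2$, so $|x|\le R-c\e R$, and $B_r(x)\subseteq B_R$. Lemma \ref{le:test}(i) applies to $\Phi^--m$, with $\Theta\ge\e r^2$. It gives $u(x)>\Phi^-(x)-m+1$, again a contradiction.
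\end{proof}

Since $\phi(y)\ge c(R-|y|)^2$ on $B_R$, it is very likely that $u>0$ throughout $B_{R-C\sqrt\e R}$. Removing the killing can only increase the odometer, so this proves the inner bound of Theorem \ref{th:ball}.

\section{The outer bound}\label{s:outer}

We keep the notation of Section \ref{s:inner}, and let $\s$ be the final configuration of $u$. Lemma \ref{le:profile} shows that $u$ is small outside $B_R$. We must show that it vanishes a little further out.

Define $s$ by $\z s^2/2=11\e R^2$. If $|z|\ge R+2s$, then $\eta$ and $\phi$ vanish on $B_{2s}(z)$. Apply Lemma \ref{le:below} with $\rho=0$ and $T=\sqrt R$ to every such $z\in B_{2R}$. Together with Lemma \ref{le:profile}, it shows that the event
\[ \mathcal G=\{u\le\sqrt R\text{ outside }B_{R+2s}\} \]
is very likely. To remove what is left we use an inequality of Stauffer and Taggi \cite{ST}, whose short proof we include.

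\begin{Lemma}\label{le:ST}
For every $y\in B_{2R}$, we have $\PP(\s(y)=1)\ge q\,\PP(y\text{ is visited})$.
\end{Lemma}
\begin{proof}
First stabilize with the marks at $y$ replaced by $1$, and call the odometer $v$. All these firings are allowed by the true marks, and $v$ is independent of the marks at $y$. If $\eta_v(y)=0$, then $y$ has never held a particle and stabilization is complete, so $y$ is not visited. Otherwise $\eta_v(y)=1$. In that case, with conditional probability $q$ we have $\xi_y(v(y))=1$, and then stabilization is complete with $\s(y)=1$.
\end{proof}

Let $N_k$ be the expected number of visited sites in $B_{2R}\setminus B_k$, and put $k_0=\lceil R+2s\rceil$. All particles start in $B_R$. So for $k_0<k\le2R$, the number of sleepers outside $B_k$ is at most the sum of $u$ over $B_k\setminus B_{k-1}$. On $\mathcal G$, this sum is at most $\sqrt R$ times the number of visited sites in that layer. Lemma \ref{le:ST} gives
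\[ qN_k\le\sqrt R\,(N_{k-1}-N_k)+n\,\PP(\mathcal G^c). \]
Iterating, we find
\[ N_{k_0+j}\le CR^d\big(1+q/\sqrt R\big)^{-j}+n\,\PP(\mathcal G^c)/q . \]
Take $j=\lceil R^{2/3}\rceil$. It is then very likely that no site of $B_{2R}\setminus B_{k_0+j}$ is visited. In that case no particle is killed, and $u$ is the odometer of $\eta$ on all of $\Z^d$. Since $k_0+j\le R+C\sqrt\e R$, this proves the outer bound.

On the same event, $u=u_{B_{3R}}$. By Lemma \ref{le:noise}, Lemma \ref{le:profile} and \eqref{eq:phi}, it is very likely that
\[ \|G_{B_{3R}}(\s-\z\one_{B_R})\|_\infty\le\|u-\tilde\phi\|_\infty+(3R)^{9/5}\le C\e R^2 . \]
Lemma \ref{le:count}, applied to the sets $D\cap B_{3R}$, gives the last assertion of Theorem \ref{th:ball}. All the exponents obtained depend only on $d$, and we take $\gamma$ smaller than each of them. \qed

\subsection{What remains open}
Our $\gamma$ is very small, and we do not determine the true fluctuation exponents. Theorem \ref{th:stat} covers boxes, balls and other convex sets, but not the arbitrary exhaustions with small boundary that are allowed in \cite[Conjecture 11]{LS24}. We also do not address the microscopic limits conjectured in \cite{LS24}.

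\appendix
\section{Potential theory and averaging}\label{app}

Throughout, $V\subseteq B_R$ and $G=G_V$.

\begin{Lemma}[Interpolation]\label{le:interp}
Let $\|f\|_\infty\le1$ and $W=Gf$. If $|W(y)|\ge h\ge C$, then $\sum_{z\in B_{\sqrt h}(y)}W(z)^2\ge ch^{2+d/2}$. Consequently $\|W\|_\infty\le C\|W\|_2^{4/(d+4)}+C$.
\end{Lemma}
\begin{proof}
The function $|W|+|\cdot-y|^2$ is subharmonic on all of $\Z^d$. So for integers $t\in[\sqrt h/4,\sqrt h/2-1]$, the average of $|W|$ over $\partial B_t(y)$ under harmonic measure from $y$ is at least $3h/4$. This measure gives mass at most $Ct^{1-d}$ to each point \cite[Lemma 6.3.7]{LawLim}. By Jensen's inequality, $\sum_{\partial B_t(y)}W^2\ge ch^2t^{d-1}$. These boundaries are disjoint, and we sum over $t$.
\end{proof}

\begin{Lemma}[Nets]\label{le:net}
Let $\mathcal F=\{f:V\to[-1,1]\}$, and let $\Pi_\ell$ be as in Step 2.
\begin{enumerate}
\item[(i)] For $0<\ell\le R$ and $0<\e\le\frac12$, the set $G\Pi_\ell\mathcal F$ is covered by $\exp(C(R/\ell)^d\log(1/\e))$ balls of radius $\e\ell^2R^{d/2}$ for the norm $\|\cdot\|_2$.
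\item[(ii)] For $1\le s\le R$, the set $G\mathcal F$ is covered by $\exp(C(R/s)^\nu)$ sets of diameter at most $Cs^2$ for the norm $\|\cdot\|_\infty$, where $\nu=d(d+4)/4$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\Delta$ on $V$. The continuous time walk is at its starting point at time $t$ with probability at most $Ct^{-d/2}$. Taking the trace of the killed heat kernel gives $ke^{-t\lambda_k}\le CR^dt^{-d/2}$, and $t=1/\lambda_k$ gives $\lambda_k\ge ck^{2/d}R^{-2}$. So $\Pi_\ell$ has rank $m\le m_0:=\lceil C(R/\ell)^d\rceil$.

The set $G\Pi_\ell\mathcal F$ lies in an $m$-dimensional ellipsoid with semi-axes $a_k=CR^{d/2}/\lambda_k$. Each of them exceeds the radius $\varrho=\e\ell^2R^{d/2}$. Comparing volumes, a $\varrho$-separated subset of the ellipsoid has cardinality at most
\[ \prod_{k\le m}\frac{3a_k}{\varrho}\le\prod_{k\le m_0}\frac C\e\Big(\frac{m_0}k\Big)^{2/d}\le(C/\e)^{m_0}. \]

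(ii) Apply (i) with $\e=\frac12$ and $\ell=R(s/R)^{(d+4)/4}$. Since $\|G(1-\Pi_\ell)f\|_2\le C\ell^2R^{d/2}$, this splits $G\mathcal F$ into $\exp(C(R/s)^\nu)$ sets of diameter at most $C\ell^2R^{d/2}$ for $\|\cdot\|_2$. Now use Lemma \ref{le:interp}.
\end{proof}

\begin{Lemma}[Patching]\label{le:patch}
Let $s\ge1$, and let $X\subset\Z^d$ come within $s/2$ of every point of $V$. Suppose that $\|G_{V\cap B_s(x)}f_0\|_\infty\le h$ for all $x\in X$. Then there is $f$ with $\|f\|_\infty\le Ch/s^2$ and $\|G(f_0-f)\|_\infty\le Ch$.
\end{Lemma}
\begin{proof}
Let $P$ be the transition operator of simple random walk killed on leaving $V$. Put $W=Gf_0$ and $T=\lceil s^2\rceil$. For $t\le T$, the value $(W-P^tW)(y)$ is the expected sum of $f_0$ over the first $t$ positions of the killed walk from $y$.

Cut this path into pieces. At the start of a piece, choose $x\in X$ within $s/2$ of the current position. End the piece when the walk leaves $U=V\cap B_s(x)$, or at time $t$. By optional stopping, the conditional expectation of the sum of $f_0$ over the piece is the value of $G_Uf_0$ at its start minus the expected value at its end. This is at most $2h$ in absolute value. Every piece except the last has displacement at least $s/2$, and the squared displacements have total expectation at most $t$. So the expected number of pieces is at most $1+4t/s^2\le9$, and $\|W-P^tW\|_\infty\le18h$.

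Take $f=(W-P^TW)/T$, for which $Gf=T^{-1}\sum_{t<T}P^tW$.
\end{proof}

\begin{Lemma}[Averaging]\label{le:avg}
Let $0<\beta\le\frac12$. Let $X_1,\dots,X_m$ be independent and centered, with $\|X_i\|_{L^p}\le p^\beta$ for all $p\ge1$. Then, with an absolute constant $C$,
\[ \Big\|\frac1m\sum_iX_i\Big\|_{L^p}\le C\min\{(p/m)^{1/2},(p/m)^\beta\}\qquad(p\ge1). \]
\end{Lemma}
\begin{proof}
The $X_i$ are sub-Gaussian with an absolute constant, which gives the bound $C(p/m)^{1/2}$. This is the minimum when $p\le m$.

Let $p\ge m$. The variables $X_i'=\beta|X_i|^{1/\beta}$ satisfy $\|X_i'\|_{L^k}\le k$ for all $k\ge1$. By Bernstein's inequality, $\|\frac1m\sum X_i'\|_{L^p}\le Cp/m$. By Jensen's inequality, $|\frac1m\sum X_i|\le(\frac1{\beta m}\sum X_i')^\beta$. Since $\beta^{-\beta}\le2$, the second bound follows.
\end{proof}

\begin{Lemma}[From Potentials To Particle Counts]\label{le:count}
Let $\|f\|_\infty\le1$ and $\|Gf\|_\infty\le\e R^2$, where $R^{-4}\le\e\le1$. Then $|\sum_Df|\le C\e^{1/4}R^d$ for every convex $D\subseteq V$.
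\end{Lemma}
\begin{proof}
Put $\ell=\e^{1/4}R$ and $\psi=\min(1,\operatorname{dist}(\cdot,\Z^d\setminus D)/\ell)$. Then $|\sum_Df-\langle\psi,f\rangle|\le C\ell R^{d-1}$. By the Cauchy--Schwarz inequality,
\[ \langle\psi,f\rangle^2\le\langle\psi,-\Delta\psi\rangle\,\langle f,Gf\rangle\le C\ell^{-2}R^d\cdot\e R^{d+2}=C\e^{1/2}R^{2d}.\qedhere \]
\end{proof}

\end{document}
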